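\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Rm}{\mathbf{Rm}}
\newcommand{\Rc}{\mathbf{Rc}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\MRc}{\mathcal{M}_{Rc}}
\newcommand{\MRm}{\mathcal{M}_{Rm}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[The second Betti number and the homotopy fiber]{The second Betti number and the homotopy fiber of a collapse with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}
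\keywords{Betti number, collapsing, homotopy fiber, infranil fibration, Ricci limit space.}

\begin{document}

\begin{abstract}
Fukaya's fibration theorem fails under a lower Ricci curvature bound, and a limit space can then have infinite second Betti number. We show that both phenomena are governed by one count of short loops. First, the quantity $\dim-b_1+b_2$ is lower semicontinuous when closed manifolds with Ricci curvature bounded below converge to an arbitrary compact space. In particular, every compact limit of such metrics on a fixed manifold has finite $b_2$. Second, if the limit is a smooth manifold, then the homotopy fiber of the Gromov--Hausdorff approximation has a virtually nilpotent fundamental group of rank at most the dimensional difference. Equality holds if and only if the approximation is homotopic to an infranil fiber bundle. The proofs carry the method of Huang and Wang for sliding short loops over to loops that may be contractible, and that no covering of the whole manifold detects.
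\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A closed manifold of bounded sectional curvature that is Gromov--Hausdorff close to a manifold $N$ of bounded geometry fibers over $N$, with infranil fibers. This is Fukaya's fibration theorem \cite{Fu, CFG}. Yamaguchi \cite{Ya} showed that a fibration still exists when the sectional curvature is only bounded below. Nothing of the kind holds for Ricci curvature: Anderson \cite{An} found almost Ricci-flat $4$-manifolds that converge to a flat $3$-torus and do not fiber over it. The limit itself can also be wild. Hupp, Naber and Wang \cite{HNW}, and then Zhou \cite{Zh}, constructed collapsed limits with infinitely generated second homology in every open set.

What survives is known in degree one. Extending the Colding--Gromov theorem \cite{Co}, Huang and Wang \cite{HW} proved that the first Betti number drops by at most the dimensional difference when the limit is smooth, and that a maximal drop forces a torus bundle. Zamora \cite{Za} extended the inequality to all compact limits. As noted in \cite{HW}, this criterion does not recognize the oldest collapse of all, that of the Berger spheres, where the first Betti number does not change.

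These results leave two questions open.
\begin{itemize}
\item[(A)] Is the second cohomology of a limit space controlled by that of the manifolds converging to it?
\item[(B)] Is there a global topological condition that is necessary and sufficient for the conclusion of Fukaya's theorem under a lower Ricci curvature bound?
\end{itemize}
We answer both questions affirmatively.

We write $\MRc(m)$ for the class of closed connected Riemannian $m$-manifolds with $\Rc_g\ge-(m-1)g$. For $D>0$ and $\iota\in(0,1]$, the class $\MRm(k,D,\iota)$ consists of the closed connected $k$-manifolds with sectional curvature in $[-1,1]$, diameter at most $D$ and injectivity radius at least $\iota$. Cohomology is \v{C}ech cohomology with rational coefficients unless stated otherwise, and $b_q=\dim H^q$, possibly infinite. The dimension of a limit space is its rectifiable dimension \cite{CN}. A manifold has \emph{$(R,v)$-bounded covering geometry} if, for every point $x$, the $R$-ball about a lift of $x$ in the universal cover of $B(x,R)$ has volume at least $v$.

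Gromov--Hausdorff approximations $\Phi_i:M_i\to X$ need not be continuous. Nevertheless, on any finite dimensional subspace of $H^q(X)$ they define a pull-back $\Phi_i^*$ for all large $i$; see \S3.1. Our first main result answers (A).

\begin{theorem}[Semicontinuity of the second Betti number]\label{thm:A}
Suppose that $M_i\in\MRc(m)$ converge to a compact space $X$ of dimension $k$, with approximations $\Phi_i:M_i\to X$. Then
\begin{equation}\label{eq:lsc}
k-b_1(X)+b_2(X)\ \le\ \liminf_{i\to\infty}\big(m-b_1(M_i)+b_2(M_i)\big).
\end{equation}
More precisely, let $V\subset H^2(X)$ be finite dimensional. There are $R,v>0$, depending only on $m$, $X$ and $V$, such that for all large $i$:
\begin{enumerate}
\item $b_1(M_i)-b_1(X)+\dim\ker\big(\Phi_i^*:V\to H^2(M_i)\big)\le m-k$;
\item if equality holds in \emph{(1)}, then $M_i$ has $(R,v)$-bounded covering geometry.
\end{enumerate}
\end{theorem}

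\begin{remark}
For $V=0$, Claim (1) is the inequality of Huang--Wang and Zamora. Claim (1) is an equality for every collapsing principal torus bundle when $V=H^2(X)$, and \eqref{eq:lsc} is an equality for the Berger spheres. The analogous bound on the kernel is false in degree three; see \S7.
\end{remark}

Since $b_1(X)$ is finite, \eqref{eq:lsc} shows that $b_2(X)<\infty$ whenever $b_2(M_i)$ is bounded. This applies to every compact limit of metrics with a uniform lower Ricci bound on a fixed closed manifold. The compact examples of \cite{HNW, Zh} with $b_2(X)=\infty$ therefore cannot be approximated with bounded topology, in any dimension.

For a smooth limit we obtain a non-abelian statement, which answers (B). A \emph{$\delta$-approximation} is a map with $\delta$-dense image that changes distances by at most $\delta$. If the target lies in $\MRm(k,D,\iota)$ and $\delta$ is small, then such a map is close to a continuous one, and two nearby continuous maps are homotopic. The rank of a finitely generated virtually nilpotent group is its Hirsch length.

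\begin{theorem}[The homotopy fiber]\label{thm:B}
Given $m$, $D$ and $\iota$, there is $\delta=\delta(m,D,\iota)>0$ with the following property. Let $M\in\MRc(m)$ and $N\in\MRm(k,D,\iota)$ with $k\le m$, and let $f:M\to N$ be a continuous $\delta$-approximation. Then the homotopy fiber $F$ of $f$ is connected, and:
\begin{enumerate}
\item $\pi_1(F)$ is finitely generated, has a nilpotent subgroup of index at most $C(m)$, and
\[
\rank\pi_1(F)\ =\ \rank\ker\big(\pi_1M\to\pi_1N\big)+\rank\coker\big(\pi_2M\to\pi_2N\big)\ \le\ m-k;
\]
\item equality holds if and only if $f$ is homotopic to the projection of a smooth fiber bundle with infranil fibers.
\end{enumerate}
\end{theorem}

So whether $M$ fibers in this way depends only on the maps that $f$ induces on $\pi_1$ and $\pi_2$. The abelian part of the theorem characterizes principal bundles.

\begin{corollary}\label{cor:principal}
In the setting of Theorem~\ref{thm:B},
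\[
b_1(M)-b_1(N)+\dim\ker\big(f^*:H^2(N)\to H^2(M)\big)\ \le\ m-k,
\]
with equality if and only if $f$ is homotopic to the projection of a principal $\mathbb{T}^{m-k}$-bundle.
\end{corollary}

This contains the theorem of \cite{HW}, and it also applies to simply connected manifolds. Under two-sided sectional curvature bounds, the role of $\pi_2$ in the stability of collapsing manifolds was discovered by Petrunin--Tuschmann \cite{PT} and Fang--Rong \cite{FR}. The next statement is of the same type, but assumes only a lower Ricci bound.

\begin{corollary}\label{cor:sphere}
In the setting of Theorem~\ref{thm:B}:
\begin{enumerate}
\item If $M$ is $2$-connected, then $b_2(N)\le m-k$. If equality holds, then $M$ is diffeomorphic to the principal torus bundle over $N$ whose Euler classes form a basis of $H^2(N;\Z)$.
\item If $N$ is diffeomorphic to $\mathbb{CP}^l$ with $l\ge1$, $m=2l+1$ and $b_2(M)=0$, then $M$ is diffeomorphic to a lens space $\mathbb{S}^{2l+1}/\Z_q$. In particular, $M$ is not an exotic sphere.
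\end{enumerate}
\end{corollary}

For Einstein metrics, the same rank decides whether the curvature blows up.

\begin{corollary}\label{cor:einstein}
Let $M_i$ be closed Einstein $m$-manifolds with $|\Rc|\le m-1$ that converge to a closed Riemannian $k$-manifold. Let $F_i$ be the homotopy fibers of continuous approximations. Then the sectional curvatures of the $M_i$ are uniformly bounded if and only if $\rank\pi_1(F_i)=m-k$ for all large $i$.
\end{corollary}

Let us compare these results with earlier criteria. Naber and Zhang \cite{NZ}, building on the Margulis lemma of Kapovitch and Wilking \cite{KW}, showed that a local cover is non-collapsed when the local fundamental group has maximal rank. Bounded covering geometry yields a fibration by the work of H.~Huang \cite{Hu} and Rong \cite{Ro}; see also \cite{HW2, Wa}. These hypotheses involve the metric and must be checked around every point. The hypothesis of \cite{HW} is global, but it is not necessary for a fibration; the bundles it produces are studied further in \cite{PWW}. For recent fibration theorems over tori under additional regularity, see \cite{HHWZ}. To our knowledge, none of these works bounds the second cohomology of the limit or gives a global criterion that is also necessary.

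The idea we take from \cite{HW} is to express a difference of Betti numbers through short loops, and then to slide the loops to a point where their number can be bounded. In \cite{HW} the loops are non-trivial in homology and the sliding takes place in the universal cover. The loops responsible for $b_2$ are different. A Hopf fiber is short and matters for the collapse, yet it is contractible. We detect such loops by the following object.

An \emph{$R$-local period} on $M$, with values in a $\Q$-vector space $A$, assigns an element $P(c)\in A$ to every loop $c$ that lies in some ball of radius $R$. We require that, on each such ball $B$, it is given by a homomorphism $H_1(B;\Z)\to A$. A class of $H^2(X)$ that dies in $M$ produces a local period, and local periods have a unique continuation property.

\begin{theorem}[Sliding of periods]\label{thm:slide}
Given $m$, $D$, $R\in(0,1]$ and $\ell>0$, there is $\rho>0$ with the following property. Let $P$ be an $R$-local period on some $M\in\MRc(m)$ with $\diam M\le D$. If $P$ vanishes on the loops of length less than $\ell$ based at one point, then $P$ vanishes on all loops of length less than $3\rho$.
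\end{theorem}

In \S2 we recall the model case and state the results that we quote. Periods are constructed in \S3, and Theorem~\ref{thm:slide} is proved in \S4. We prove Theorem~\ref{thm:A} in \S5, and Theorem~\ref{thm:B} with its corollaries in \S6. The last section shows where the results stop.

\section{Background and preliminary discussion}

\subsection{A precursor for fiber bundles}
Let $f:M\to N$ be a fibration of connected spaces with connected fiber $F$. Then there are exact sequences
\begin{gather}
\pi_2(M)\to\pi_2(N)\to\pi_1(F)\to\pi_1(M)\to\pi_1(N)\to1,\label{eq:homotopy}\\
H_2(M;\Q)\to H_2(N;\Q)\to H_1(F;\Q)_{\pi_1(N)}\to H_1(M;\Q)\to H_1(N;\Q)\to0,\label{eq:five}
\end{gather}
where the subscript denotes coinvariants. For closed manifolds $M$ and $N$, the second sequence gives
\begin{equation}\label{eq:defect}
b_1(M)-b_1(N)+\dim\ker\big(f^*:H^2(N)\to H^2(M)\big)\ =\ \dim H_1(F;\Q)_{\pi_1(N)}.
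\end{equation}
If $F$ is an infranil manifold of dimension $m-k$, then $\rank\pi_1(F)=m-k$ and the right-hand side is at most $m-k$. This is the source of our inequalities. Under a lower Ricci bound there is no bundle to begin with, and the local topology of $M$ can change from point to point, as it does in Anderson's examples.

\subsection{Local fundamental groups and covering geometry}
We write $\mathbb{B}^k(r)$ for the Euclidean ball and $|\cdot|$ for volume. Gromov--Hausdorff distances between balls are pointed.

\begin{theorem}[Kapovitch--Wilking, Naber--Zhang]\label{thm:NZ}
There are positive constants $\delta_0<10^{-1}$, $v_0$ and $C$, depending only on $m$, with the following property. Let $M\in\MRc(m)$, $x\in M$, $t\in(0,1]$ and $k\le m$, and suppose that
\begin{equation}\label{eq:close}
d_{GH}\big(B(x,2t),\mathbb{B}^k(2t)\big)<\delta_0t.
\end{equation}
Let $\Gamma(x,t)\le\pi_1(B(x,2t),x)$ be generated by the loops of length less than $2\delta_0t$.
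\begin{enumerate}
\item The group $\Gamma(x,t)$ is finitely generated, has a nilpotent subgroup of index at most $C$, and has rank at most $m-k$.
\item Let $(\hat B,\hat x)\to(B(x,2t),x)$ be a connected normal covering. If the image of $\Gamma(x,t)$ in the deck group has rank $m-k$, then $|B(\hat x,t)|\ge v_0t^m$.
\item If $M$ is Einstein with $|\Rc|\le m-1$ and $\rank\Gamma(x,t)=m-k$, then $|\Rm|\le Ct^{-2}$ on $B(x,t)$.
\end{enumerate}
\end{theorem}

After rescaling, Claim (1) is \cite[Theorem 1]{KW} together with \cite[Theorem 2.27]{NZ}. Claim (2) is \cite[Proposition 5.4]{NZ}, also stated in \cite[\S2.3]{HRW}, combined with volume convergence \cite{Co}. Claim (3) is part of \cite[Theorem 1.1]{NZ}. One constant $\delta_0$ serves for all three: decreasing it replaces $\Gamma(x,t)$ by a subgroup, and the rank cannot exceed $m-k$.

\begin{theorem}[Rong {\cite[Theorem B]{Ro}}]\label{thm:Rong}
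Given $m,D,\iota,R,v$, there is $\delta_1>0$ with the following property. Suppose that $M\in\MRc(m)$ has $(R,v)$-bounded covering geometry, that $N\in\MRm(k,D,\iota)$, and that $f:M\to N$ is a continuous $\delta_1$-approximation. Then $f$ is homotopic to the projection of a smooth fiber bundle with infranil fibers and affine structure group.
\end{theorem}

The bundle map of \cite{Ro} is itself an approximation, with error tending to zero with $\delta_1$. It thus differs from $f$ by an almost isometry of $N$, and such a map is close to a diffeomorphism. After composing with this diffeomorphism, the bundle map is close to $f$, hence homotopic to it.

\subsection{Outlining the proofs}
The left-hand side of Theorem~\ref{thm:A}(1) measures a space of pairs, each consisting of a $2$-cocycle on $X$ and a primitive of its pull-back to $M_i$. Every such pair has a local period. If the period vanishes on all loops of a definite length, then the primitive can be moved back to $X$, and the pair comes from $H^1(X)$. By Theorem~\ref{thm:slide}, this vanishing can be tested at a single point. We take that point close to a regular point of $X$, where Theorem~\ref{thm:NZ} leaves room for only $m-k$ independent periods.

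For Theorem~\ref{thm:B} the periods take values in $\pi_1(F)$. Since $N$ is almost Euclidean at a definite scale around every point, loops can be slid without passing to their powers. We deduce that $\pi_1(F)$ is a quotient of the local group at every point of $M$.

\section{Second cohomology classes and periods of short loops}

\subsection{Cochains at a fixed scale}
For a metric space $Y$ and $r>0$, let $C^q_r(Y)$ be the space of all $\Q$-valued functions on ordered $(q+1)$-tuples of diameter less than $r$. The coboundary is
\[
d\omega(y_0,\dots,y_{q+1})=\sum_j(-1)^j\omega(y_0,\dots,\widehat{y_j},\dots,y_{q+1}),
\]
and we write $H^q_r(Y)$ for the cohomology. There are restriction maps to smaller scales. If $Y$ is compact, the direct limit of $C^*_r(Y)$ as $r\to0$ is the Alexander--Spanier complex, so that $H^q(Y)=\varinjlim H^q_r(Y)$; see \cite[Chapter 6]{Sp}. We call the elements of the limit complex \emph{germs}.

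Let $M_i\to X$ as in Theorem~\ref{thm:A}. Choose $\varepsilon_i\to0$ and maps $\Psi_i:X\to M_i$ such that $\Phi_i$ and $\Psi_i$ change distances by at most $\varepsilon_i$, and both compositions move points by at most $\varepsilon_i$. For $r>\varepsilon_i$ these maps induce
\[
\Phi_i^*:H^q_r(X)\to H^q_{r-\varepsilon_i}(M_i),\qquad \Psi_i^*:H^q_r(M_i)\to H^q_{r-\varepsilon_i}(X).
\]
For $r>2\varepsilon_i$, the usual prism operator between a composition and the identity shows that
\begin{equation}\label{eq:prism}
\Psi_i^*\Phi_i^*\ \text{ and }\ \Phi_i^*\Psi_i^*\ \text{ are the restriction maps from scale $r$ to scale $r-2\varepsilon_i$.}
\end{equation}

A finite dimensional subspace $V\subset H^q(X)$ can be represented by cocycles at one scale. This defines $\Phi_i^*:V\to H^q(M_i)$ for large $i$. Two choices of representatives become cohomologous at some smaller scale, so they define the same map for large $i$.

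The following facts are standard; compare \cite{SW}.

\begin{lemma}\label{lem:H1}
If $Y$ is a compact geodesic space, then all restriction maps $H^1_r(Y)\to H^1_s(Y)$ are injective, and hence so is $H^1_r(Y)\to H^1(Y)$. For a limit $X$ as above, $b_1(X)<\infty$.
\end{lemma}

\begin{proof}
Suppose that a cocycle $\theta\in C^1_r(Y)$ equals $du$ at scale $s$. Given $y,z$ with $d(y,z)<r$, subdivide a minimal geodesic from $y$ to $z$ into steps shorter than $s$. The geodesic has diameter less than $r$. By the cocycle identity, $(\theta-du)(y,z)$ is the sum of the values on the steps, which is zero.

Together with \eqref{eq:prism}, this shows that $H^1_r(X)$ injects into $H^1(M_i)$ once $2\varepsilon_i<r$. The numbers $b_1(M_i)$ are uniformly bounded by Gromov's estimate \cite{Gr}. So $\dim H^1_r(X)$ is bounded independently of $r$.
\end{proof}

\subsection{The period of a primitive}
Let $M$ be a closed Riemannian manifold. Fix a cocycle $\omega\in C^2_{2R}(M)$ and a cochain $\theta\in C^1_s(M)$, with $0<s\le2R$, such that $d\theta=\omega$ at scale $s$. The point is that $s$ may be far smaller than $R$.

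For $x\in M$ and $y,z\in B(x,R)$, set $\eta_x(y,z)=\omega(x,y,z)$. Evaluating $d\omega=0$ on $(x,y,z,w)$ gives $d\eta_x=\omega$ on $B(x,R)$. Thus $\theta-\eta_x$ is a cocycle at scale $s$ on this ball.

Given a path $c$ in $B(x,R)$, choose consecutive points $c_0,\dots,c_l$ that cut it into pieces of diameter less than $s$, and put
\[
I_x(c)=\sum_{j=1}^{l}(\theta-\eta_x)(c_{j-1},c_j).
\]
By the cocycle identity this does not depend on the subdivision. It is additive under concatenation. It is also invariant under homotopies in $B(x,R)$ with fixed ends, as one sees by cutting a homotopy into small triangles.

\begin{lemma}\label{lem:period}
For a loop $c$ in $B(x,R)$, the number $P(c)=I_x(c)$ does not depend on $x$. It defines an $R$-local period. This period is linear in $(\omega,\theta)$, depends on $\theta$ only through its germ, and vanishes for the pairs $(0,du)$.
\end{lemma}

\begin{proof}
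If $y,z\in B(x,R)\cap B(x',R)$, then $(x,x',y,z)$ has diameter less than $2R$. Evaluating $d\omega=0$ on this tuple gives
\begin{equation}\label{eq:change}
\eta_x(y,z)-\eta_{x'}(y,z)=u(z)-u(y),\qquad\text{where } u=\omega(x,x',\cdot).
\end{equation}
The right-hand side sums to zero along a loop. The other claims follow from the properties of $I_x$ listed above.
\end{proof}

The period is the only obstruction to extending $\theta$ to a larger scale.

\begin{lemma}\label{lem:extend}
Let $\rho\le R/2$, and suppose that $P$ vanishes on all loops of length less than $3\rho$. Then there is $\theta'\in C^1_\rho(M)$ with the same germ as $\theta$ such that $d\theta'=\omega$ at scale $\rho$.
\end{lemma}

\begin{proof}
For each pair with $d(y,z)<\rho$, choose a minimal geodesic $c_{yz}$ from $y$ to $z$, and set
\[
\theta'(y,z)=I_x(c_{yz})+\eta_x(y,z),
\]
where $x$ is any point with $c_{yz}\subset B(x,R)$. By \eqref{eq:change} the value does not depend on $x$. If $d(y,z)<s$, then $c_{yz}$ needs no subdivision, and $\theta'(y,z)=\theta(y,z)$.

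Let $(y,z,w)$ have diameter less than $\rho$. The three geodesics lie in $B(y,R)$, so we may use $x=y$ for all of them. This gives
\[
d\theta'(y,z,w)=P\big(c_{yz}\ast c_{zw}\ast c_{yw}^{-1}\big)+d\eta_y(y,z,w)=\omega(y,z,w),
\]
because the triangle has length less than $3\rho$.
\end{proof}

\section{Sliding short loops through local covers}

We apply the Bishop--Gromov inequality in covers of metric balls. These covers are incomplete, but the closed ball $\overline{B}(\hat y,a)$ in a cover of $B(x,R)$ is compact whenever $d(x,y)+a<R$, and this is all that the inequality requires. Let $V_{-1}(a)$ be the volume of an $a$-ball in hyperbolic $m$-space.

\subsection{Unique continuation of periods}
A single step of the sliding is the packing argument of \cite[Lemma 5.2]{NZ}, which is also used in \cite[\S5]{HW}. It replaces a loop by one of its powers. A non-zero period survives this, and since it is defined on every ball, the step can be repeated in a different cover.

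\begin{proof}[Proof of Theorem~\ref{thm:slide}]
For $0<a\le R/10$, let $J$ be the least integer larger than $V_{-1}(R/2)/V_{-1}(a/2)$, and set $\sigma(a)=R/(10J)$.

\textbf{Claim.} If $P$ vanishes on the loops of length less than $a$ based at $z$, and $d(y,z)\le R/10$, then $P$ vanishes on the loops of length less than $\sigma(a)$ based at $y$.

Let $c$ be a loop at $y$ of length less than $\sigma(a)$. In the universal cover of $B(y,R)$, choose lifts $\hat y$ and $\hat z$ at distance at most $R/10$. Let $\gamma$ be the deck transformation defined by $c$ and $\hat y$. For $0\le j\le J$,
\[
d(\gamma^j\hat z,\hat z)\le 2d(\hat y,\hat z)+j\,d(\gamma\hat y,\hat y)\le 3R/10.
\]
The balls $B(\gamma^j\hat z,a/2)$ thus lie in $B(\hat z,R/2)$, and they have equal volumes. By the Bishop--Gromov inequality and the choice of $J$, they are not pairwise disjoint. Hence $d(\gamma^j\hat z,\hat z)<a$ for some $1\le j\le J$.

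A path of length less than $a$ from $\hat z$ to $\gamma^j\hat z$ projects to a loop at $z$, which has period zero. This loop is freely homotopic in $B(y,R)$ to the $j$-th power of $c$. So $jP(c)=0$, and the Claim follows.

Every point is reached from the given base point in $L=\lceil10D/R\rceil$ steps of length at most $R/10$. Applying the Claim $L$ times proves the theorem, with $3\rho$ equal to the $L$-th iterate of $\sigma$ at $\min\{\ell,R/10\}$.
\end{proof}

\subsection{The covers defined by a period}
Let $P$ be an $R$-local period, with $R\le1$, on some $M\in\MRc(m)$ of diameter at most $D$. Every ball of radius at most $R$ has a connected normal cover corresponding to the kernel of $P$, which we call its \emph{$P$-cover}. For $a\le R$, let $\hat V(y,a)$ be the volume of the $a$-ball about a lift of $y$ in the $P$-cover of $B(y,R)$.

\begin{lemma}\label{lem:volume}
\begin{enumerate}
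\item If $d(y,y')+a\le R'\le R$, then the $a$-ball about a lift of $y$ in the $P$-cover of $B(y',R')$ has volume $\hat V(y,a)$.
\item For all $x,y\in M$ we have $\hat V(y,R/10)\ge c(m,D,R)\,\hat V(x,R/10)$, where $c(m,D,R)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ball in (1) consists of the end points of lifts of the paths from $y$ of length less than $a$. All these paths stay in $B(y',R')$. Two of them, $c$ and $c'$, with the same end point $z$, have lifts with the same end point if and only if $P(c\ast c'^{-1})=0$. The volume is the integral over $z$ of the number of equivalence classes, and this number does not involve $y'$ or $R'$.

If $d(y,y')\le R/10$, then (1) and the Bishop--Gromov inequality in the $P$-cover of $B(y,R)$ give
\[
\hat V(y',R/10)\le\hat V(y,R/5)\le\frac{V_{-1}(R/5)}{V_{-1}(R/10)}\,\hat V(y,R/10).
\]
Iterating $\lceil10D/R\rceil$ times proves (2).
\end{proof}

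\subsection{Sliding without powers}
Near a Euclidean ball, no powers are needed. The next lemma is a local form of an argument of Fukaya--Yamaguchi \cite{FY} and Kapovitch--Wilking \cite[\S2]{KW}. We include the proof.

\begin{lemma}\label{lem:generate}
For every $\varepsilon>0$ there is $\eta=\eta(m,\varepsilon)\in(0,10^{-2})$ with the following property. Let $(M,g)$ be a complete $m$-manifold with $\Rc\ge-\eta g$, and suppose that
\[
d_{GH}\big(B(x,\eta^{-1}),\mathbb{B}^k(\eta^{-1})\big)<\eta
\]
for some $k\le m$. Then every loop at $x$ of length at most $10$ is homotopic in $B(x,\eta^{-1})$ to a product of loops at $x$ of length less than $\varepsilon$.
\end{lemma}

\begin{proof}
Suppose that there are counterexamples $(M_i,x_i)$ with $\eta_i\to0$ and a fixed $k$. Let $(\hat B_i,\hat x_i)$ be the universal cover of $B(x_i,\eta_i^{-1})$, with deck group $G_i$. Let $\gamma_i\in G_i$ be the class of the offending loop.

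A subsequence of $(\hat B_i,\hat x_i,G_i)$ converges equivariantly to some $(Y,y,G)$, with $Y/G=\R^k$; see \cite[\S3]{FY}. The space $Y$ is proper and geodesic. It satisfies the splitting theorem, since the almost splitting theorem of \cite{CC} is local.

Let $q=(q_1,\dots,q_k):Y\to\R^k$ be the quotient map, with $q(y)=0$. The $j$-th coordinate axis lifts to a line $\lambda$ through $y$, which splits off a factor $\R$ of $Y$. As $q_j$ is $1$-Lipschitz and $q_j(\lambda(t))=t$, we have
\[
t-d(z,\lambda(t))\ \le\ q_j(z)\ \le\ d(z,\lambda(-t))-t
\]
for all $z\in Y$. Letting $t\to\infty$ shows that $q_j$ is the coordinate of this factor. So $q$ is affine along geodesics, and the orbit $Gy=q^{-1}(0)$ is convex.

After passing to a subsequence, $\gamma_i\hat x_i$ converges to a point $z\in Gy$. Choose points $y=z_0,\dots,z_l=z$ of $Gy$ with consecutive distances less than $\varepsilon/2$. There are $h_{a,i}\in G_i$ with $h_{a,i}\hat x_i\to z_a$, where $h_{0,i}=1$ and $h_{l,i}=\gamma_i$. For large $i$, each $h_{a-1,i}^{-1}h_{a,i}$ moves $\hat x_i$ by less than $\varepsilon$, so it is represented by a loop of length less than $\varepsilon$. The product of these elements is $\gamma_i$, a contradiction.
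\end{proof}

\section{The Betti numbers and the dimensional difference}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We first fix the scales. Put $D=\diam X+1$. Choose $R\in(0,1]$ and a space $Z\subset C^2_{4R}(X)$ of cocycles that maps isomorphically onto $V$.

By \cite{CN}, there is a point $x\in X$ whose tangent cone is $\R^k$. Fix $t\le R/10$ such that $d_{GH}(B(x,2t),\mathbb{B}^k(2t))<\delta_0t/2$. Let $\rho$ be given by Theorem~\ref{thm:slide} for $\ell=2\delta_0t$, and decrease it so that $\rho\le R/2$. These choices depend only on $m$, $X$ and $V$.

Choose points $x_i\in M_i$ converging to $x$. From now on, $i$ is so large that $\diam M_i\le D$, that $2\varepsilon_i<\rho$, and that \eqref{eq:close} holds at $x_i$. Write $\Gamma_i=\Gamma(x_i,t)$. For $\omega\in Z$, the pull-back $\Phi_i^*\omega$ is a cocycle in $C^2_{2R}(M_i)$.

\emph{Step 1: the space of primitives.} Consider the pairs $(\omega,\theta)$ in which $\omega\in Z$ and $\theta$ is the germ of a $1$-cochain on $M_i$ with $d\theta=\Phi_i^*\omega$. Let $W_i$ be the space of these pairs modulo those of the form $(0,du)$. There is an exact sequence
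\[
0\to H^1(M_i)\to W_i\to\ker(\Phi_i^*|_V)\to0,
\]
and therefore
\begin{equation}\label{eq:dimW}
\dim W_i=b_1(M_i)+\dim\ker(\Phi_i^*|_V).
\end{equation}
By Lemma~\ref{lem:period}, each element of $W_i$ has an $R$-local period. Restricting it to $B(x_i,2t)$ gives a linear map
\[
\mathcal{P}_i:W_i\to\Hom(\Gamma_i,\Q).
\]
By Theorem~\ref{thm:NZ}(1), the target has dimension at most $\rank\Gamma_i\le m-k$.

\emph{Step 2: $\dim\ker\mathcal{P}_i\le b_1(X)$.} Let $(\omega,\theta)$ represent an element of the kernel. Its period vanishes on the loops of length less than $\ell$ at $x_i$. By Theorem~\ref{thm:slide}, it vanishes on all loops of length less than $3\rho$. Lemma~\ref{lem:extend} gives $\theta'\in C^1_\rho(M_i)$, with germ $\theta$, such that $d\theta'=\Phi_i^*\omega$ at scale $\rho$.

Apply $\Psi_i^*$ and use \eqref{eq:prism}. We find that $\omega$ is a coboundary on $X$ at scale $\rho-\varepsilon_i$. Since $Z$ injects into $H^2(X)$, this forces $\omega=0$.

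Thus $\theta'$ is a cocycle, and our element lies in the image of $H^1_\rho(M_i)\to H^1(M_i)$. By \eqref{eq:prism}, this map factors through $H^1_{\rho-\varepsilon_i}(X)$. By Lemma~\ref{lem:H1}, the latter space has dimension at most $b_1(X)$.

\emph{Step 3: the inequalities.} The first two steps give $\dim W_i\le b_1(X)+m-k$. In view of \eqref{eq:dimW}, this is Claim (1). It follows that, for all large $i$,
\[
\dim V\ \le\ b_2(M_i)+\dim\ker(\Phi_i^*|_V)\ \le\ b_2(M_i)-b_1(M_i)+b_1(X)+m-k.
\]
Taking the lower limit in $i$, and then the supremum over $V$, proves \eqref{eq:lsc}.

\emph{Step 4: equality.} If equality holds in (1), then the image of $\mathcal{P}_i$ has dimension $m-k$. Choose $m-k$ elements of $W_i$ with independent images, and combine their periods into one period $P$ with values in $\Q^{m-k}$. Then $P(\Gamma_i)$ has rank $m-k$.

Apply Theorem~\ref{thm:NZ}(2) to the $P$-cover of $B(x_i,2t)$. Together with Lemma~\ref{lem:volume}(1), it gives
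\[
\hat V(x_i,R/10)\ \ge\ \hat V(x_i,t)\ \ge\ v_0t^m.
\]
By Lemma~\ref{lem:volume}(2), we have $\hat V(y,R/10)\ge v:=c(m,D,R)v_0t^m$ for every $y\in M_i$. Passing from the $P$-cover of $B(y,R)$ to its universal cover does not decrease the volumes of balls. This proves Claim (2).
\end{proof}

\section{The homotopy fiber and the rigidity case}

\subsection{Short loops generate the fundamental group of the fiber}
Let $M$, $N$ and $f$ be as in Theorem~\ref{thm:B}. Put $R=\iota/4$. Balls in $N$ of radius at most $2R$ are convex and contractible. Let $\eta=\eta(m,2\delta_0)$ be given by Lemma~\ref{lem:generate}.

Balls of small radius $a$ in $N$ are $O(a^3)$-close to Euclidean balls, uniformly in $N$. We can therefore choose first $s=s(m,\iota)\le\eta R$ and then $\delta\le s/100$ so that, at every $x\in M$:
\begin{itemize}
\item the hypotheses of Lemma~\ref{lem:generate} hold for the metric $s^{-2}g$;
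\item condition \eqref{eq:close} holds with $t=s$.
\end{itemize}
We are free to decrease $\delta$ later without changing $s$.

For $x\in M$, let $\Pi_x$ be the second homotopy group of the mapping cylinder of $f$ relative to $M$, based at $x$. It is the fundamental group of the homotopy fiber at $x$. Its elements are represented by pairs $(c,\Delta)$, where $c$ is a loop at $x$ and $\Delta$ is a disc in $N$ bounded by $f\circ c$. A path $\sigma$ in $M$ from $x$ to $y$ induces an isomorphism $\sigma_\#:\Pi_y\to\Pi_x$.

The map $f$ sends $B(x,R)$ into the contractible ball $U_x=B(f(x),2R)$. Filling loops inside $U_x$ thus defines a homomorphism
\[
j_x:\pi_1(B(x,R),x)\to\Pi_x.
\]
These maps are the non-abelian counterpart of a local period. Suppose that a path $\sigma$ from $x$ to $y$ and a loop $c$ at $y$ both lie in $B(x,10s)$. Their images then lie in one convex ball contained in $U_x\cap U_y$, and so
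\begin{equation}\label{eq:transport}
\sigma_\#\,j_y(c)=j_x(\sigma\ast c\ast\sigma^{-1}).
\end{equation}

\begin{proposition}\label{prop:onto}
The homotopy fiber of $f$ is connected. For every $x\in M$, the map $j_x$ induces a surjection $\Gamma(x,s)\to\Pi_x$.
\end{proposition}

\begin{proof}
Let $\Pi'_x\le\Pi_x$ be the image of $\Gamma(x,s)$. Since $s/\eta\le R$, Lemma~\ref{lem:generate} shows that
\begin{equation}\label{eq:tens}
j_x(c)\in\Pi'_x\quad\text{for every loop $c$ at $x$ of length at most $10s$.}
\end{equation}

\emph{Step 1: transport preserves these subgroups.} Let $\sigma$ be a path of length at most $s$ from $x$ to $y$. Let $c$ be a loop at $y$ of length less than $2\delta_0s$. Then $\sigma\ast c\ast\sigma^{-1}$ has length at most $10s$. By \eqref{eq:transport} and \eqref{eq:tens}, we get $\sigma_\#\Pi'_y\subset\Pi'_x$. Any path is homotopic to a concatenation of such short paths, so this inclusion holds for every $\sigma$.

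\emph{Step 2: cutting a disc into small squares.} This step follows the grid argument of \cite[\S3]{HW}. Represent an element of $\Pi_x$ by $(c,\Delta)$, where $c$ is piecewise geodesic and $\Delta:[0,1]^2\to N$. Subdivide $[0,1]^2$ by a grid with $1$-skeleton $L$. Take the grid so fine that $\Delta$ maps each square to a set of diameter less than $\delta$, and that $c$ has length less than $\delta$ on each boundary edge.

Define $h:L\to M$ as follows. On $\partial[0,1]^2$ let $h=c$. At an interior vertex $a$, choose $h(a)$ with $d(f(h(a)),\Delta(a))\le\delta$. Adjacent vertices then have images at distance at most $4\delta$, and on the remaining edges we join them by minimal geodesics.

For a square $Q$ with a vertex $a$, both $\Delta(Q)$ and $f(h(\partial Q))$ lie in the convex ball $B(\Delta(a),10\delta)$. On $L$, deform $\Delta$ to $f\circ h$ along minimal geodesics of $N$. This homotopy is constant on $\partial[0,1]^2$, and it extends over each square inside the corresponding ball. We may therefore assume that $\Delta=f\circ h$ on $L$, and that each square is mapped into a ball of radius $10\delta$.

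\emph{Step 3: conclusion.} The pair $(h,\Delta)$ induces a homomorphism
\[
\pi_1(L)\cong\pi_2\big([0,1]^2,L\big)\to\Pi_x,
\]
which sends the boundary loop of $[0,1]^2$ to the given element. The group $\pi_1(L)$ is generated by the boundaries of the squares, each joined to the base point by a path in $L$.

Such a generator is sent to $\sigma_\#j_y(h|_{\partial Q})$, where $y$ is the image of a vertex of $Q$ and $\sigma$ is a path in $M$. Indeed, $\Delta(Q)\subset U_y$. The loop $h|_{\partial Q}$ has length at most $16\delta\le10s$. By \eqref{eq:tens} and Step 1, every generator is sent into $\Pi'_x$. Hence $\Pi'_x=\Pi_x$.

Finally, the construction of $h$, applied to a subdivided circle, shows that every loop in $N$ based at $f(x)$ is homotopic to the image of a loop at $x$. So $\pi_1(M)\to\pi_1(N)$ is onto, and the homotopy fiber is connected.
\end{proof}

\subsection{Rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
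By Proposition~\ref{prop:onto}, the group $\pi_1(F)$ is a quotient of $\Gamma(x,s)$ for every $x\in M$. Claim (1) follows from Theorem~\ref{thm:NZ}(1), and the formula for the rank follows from \eqref{eq:homotopy}.

Suppose that $\rank\pi_1(F)=m-k$. Then
\begin{equation}\label{eq:everywhere}
\rank\Gamma(x,s)=m-k\qquad\text{for every }x\in M.
\end{equation}
Apply Theorem~\ref{thm:NZ}(2) to the universal cover of $B(x,2s)$. It shows that $M$ has $(2s,v_0s^m)$-bounded covering geometry. These constants do not depend on $\delta$, so we may require $\delta$ to be smaller than the corresponding $\delta_1$ of Theorem~\ref{thm:Rong}. That theorem provides the fiber bundle, with affine structure group.

Conversely, suppose that $f$ is homotopic to such a bundle. Then $F$ is homotopy equivalent to an infranil manifold of dimension $m-k$, whose fundamental group has rank $m-k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:principal}]
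Replace $f$ by a fibration with fiber $F$. By \eqref{eq:defect}, the quantity in question is
\[
\dim H_1(F;\Q)_{\pi_1(N)}\ \le\ \dim H_1(F;\Q)\ \le\ \rank\pi_1(F)\ \le\ m-k.
\]
Suppose that equality holds throughout. By the proof of Theorem~\ref{thm:B}, we may assume that $f$ is an infranil bundle with affine structure group and fiber $F$. The surjection
\[
\pi_1(F)\to H_1(F;\Z)/\mathrm{torsion}\cong\Z^{m-k}
\]
has a kernel of rank zero. This kernel is finite, hence trivial, because $\pi_1(F)$ is torsion free. So $F$ is a torus, and the structure group lies in $\mathbb{T}^{m-k}\rtimes GL(m-k,\Z)$.

Equality in the first inequality means that $\pi_1(N)$ acts trivially on $H_1(F;\Q)$, and hence on $H_1(F;\Z)$. The structure group therefore reduces to translations, and the bundle is principal.

Conversely, a principal torus bundle has trivial monodromy, and \eqref{eq:defect} gives equality.
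\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sphere}]
(1) The manifold $N$ is simply connected, since $\pi_1(M)\to\pi_1(N)$ is onto. As $H^2(M)=0$, Corollary~\ref{cor:principal} gives $b_2(N)\le m-k$. In the case of equality, $M$ is a principal $\mathbb{T}^{m-k}$-bundle over $N$. By \eqref{eq:homotopy}, the boundary map $H_2(N;\Z)=\pi_2(N)\to\Z^{m-k}$ is an isomorphism. This map is given by the Euler classes, which thus form a basis. Any two bases differ by an automorphism of the torus, so the total space is determined up to diffeomorphism.

(2) The kernel of $f^*$ on $H^2(N)$ has dimension $1=m-k$. Since $b_1(N)=0$, Corollary~\ref{cor:principal} holds with equality, and $M$ is a principal circle bundle over $\mathbb{CP}^l$. Its Euler class is non-zero because $b_2(M)=0$. If this class is $\pm q$ times the generator, then $M$ is $\mathbb{S}^{2l+1}/\Z_q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:einstein}]
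After one rescaling, the limit belongs to some $\MRm(k,D,\iota)$. If $i$ is large and $\rank\pi_1(F_i)=m-k$, then \eqref{eq:everywhere} and Theorem~\ref{thm:NZ}(3) give $|\Rm|\le Cs^{-2}$ on $M_i$. Conversely, if the curvatures are uniformly bounded, then Fukaya's theorem \cite{Fu} shows that the approximations are homotopic to infranil bundles for large $i$.
\end{proof}

\section{Further discussions}

Theorem~\ref{thm:A}(1) does not extend to degree three, even without collapse. Otsu \cite{Ot} constructed non-collapsing metrics of positive Ricci curvature on $\mathbb{S}^2\times\mathbb{S}^3$ that converge to a suspension $X$ of $\mathbb{S}^2\times\mathbb{S}^2$. Here $b_3(X)=2$ and $b_3(\mathbb{S}^2\times\mathbb{S}^3)=1$. The pull-back on $H^3(X)$ thus has a kernel, although $m=k$.

Theorem~\ref{thm:B} needs a regular metric on the limit, and not only a manifold topology. Let $\Z_2$ act on $\mathbb{T}^2\times\mathbb{S}^1$ by $-1$ on the first factor and by a half turn on the second. Shrinking the circle gives flat $3$-manifolds that converge to $\mathbb{T}^2/\pm1$, which is homeomorphic to $\mathbb{S}^2$. The kernel on fundamental groups has rank $3$, while $m-k=1$. Theorem~\ref{thm:A} does apply to this example, with equality in Claim (1).

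Two questions remain that we have not settled. Over a singular limit, equality in Theorem~\ref{thm:A}(1) gives non-collapsed local covers, but we do not derive a singular fibration from it. We also do not know whether the equality case of Corollary~\ref{cor:principal} has a counterpart with coefficients in $\Z/p$ for a large prime $p$. The sliding of periods works for such coefficients, since the powers in \S4.1 are bounded. However, Theorem~\ref{thm:NZ}(2) requires elements of infinite order.

\end{document}
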